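\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hypertexnames=false]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^{n}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\bC}{\overline{C}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\tmu}{\widetilde{\mu}}
\newcommand{\tK}{\widetilde{K}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[Non-collapsing and the even dual Minkowski problem]{A non-collapsing estimate for dual curvature measures with applications to even and capillary Minkowski problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
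We study the even dual Minkowski problem in $\R^{n+1}$ for $q>n+1$. To an even measure we attach a finite simplicial complex, formed from the minimal subspaces on which the subspace mass inequality fails. Outside a discrete set of exponents, we prove that the measure is a $q$-th dual curvature measure whenever this complex is not contractible. In $\R^2$ and $\R^3$ no weaker condition on these subspaces suffices. We also prove that, in contrast with the range $0<q\le n+1$, the masses of subspaces do not determine solvability. In particular, the necessary condition of Henk and Pollehn is not sufficient. The same method solves the even discrete $L_p$ dual Minkowski problem for all $p<0$ and $q>n$, including the even discrete $L_p$ Minkowski problem for all $p<0$. It also gives weak solutions of the corresponding capillary problems.
\end{abstract}

\maketitle

\section{Introduction}
Minkowski problems ask which measures on the unit sphere arise from convex bodies by a given geometric construction. Let $n\geq1$, and let $K\subset\R^{n+1}$ be a convex body with the origin in its interior, with support function $h_K$ and Gauss map $\nu_K$. The dual curvature measures $\tC_q=\tC_{0,q}$ of Huang, Lutwak, Yang and Zhang \cite{HLYZ16} and their $L_p$ versions \cite{LYZ18} are given by
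\begin{equation}\label{eq:def}
\tC_{p,q}(K,\omega)=\frac1{n+1}\int_{\nu_K^{-1}(\omega)}\langle x,\nu_K(x)\rangle^{1-p}|x|^{q-n-1}\,d\mathcal H^n(x),\quad\omega\subset\Sn .
\end{equation}
The $L_p$ dual Minkowski problem asks when a measure $\mu$ equals $\tC_{p,q}(K,\cdot)$ for some $K$. It is the dual Minkowski problem when $p=0$, and the $L_p$ Minkowski problem when $q=n+1$. In the even problem, $\mu$ is even and $K$ belongs to the class $\cK_e$ of origin-symmetric convex bodies. For smooth data the problem becomes
\begin{equation}\label{eq:pde}
\det(\nabla^2h+hI)=fh^{p-1}(h^2+|\nabla h|^2)^{\frac{n+1-q}2}.
\end{equation}

Following the work of Mei, Wang and Weng \cite{MWW25}, Eq.~\eqref{eq:pde} has also been studied on a spherical cap with a Robin boundary condition. There it describes capillary hypersurfaces in a half-space. For acute contact angles, J.~Hu, Y.~Hu and Yang \cite{HHY26} solved this problem for $p>q$ (see also \cite{G26}), and for $1<p<q$ with even data and no upper bound on $q$. Their main tool is a non-collapsing estimate. It comes from a John ellipsoid theorem and a gradient estimate that requires $p>\min\{1,q\}$. Reflecting an even capillary body in its supporting hyperplane produces a member of $\cK_e$, so the underlying question is the even problem for measures. For $p,q>0$ with $p\neq q$, it was answered by Huang and Zhao \cite{HZ18}. We consider $p\le0$ and large $q$, where collapsing does occur.

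Write $\mu(L)$ for $\mu(L\cap\Sn)$ and $|\mu|$ for $\mu(\Sn)$, and call a linear subspace $L$ proper if $0<\dim L\le n$. For $0<q\le n+1$, solvability of the even dual Minkowski problem is decided by the numbers $\mu(L)$. The case $q=n+1$ is the theorem of B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ13}. For $0<q<n+1$, by \cite{HLYZ16,BHP18,Z18,BLYZZ19}, the necessary and sufficient condition is the subspace mass inequality
\begin{equation}\label{eq:smi}
\frac{\mu(L)}{|\mu|}<\min\Big\{\frac{\dim L}q,1\Big\}\quad\text{for every proper subspace }L.
\end{equation}
The range $q>n+1$ has remained open. Smooth positive even densities were treated in \cite{CHZ19}, and uniqueness is discussed in \cite{XY26}. For $q\geq n+2$, Henk and Pollehn \cite{HP18} proved the sharp necessary condition
\begin{equation}\label{eq:hp}
\frac{\mu(L)}{|\mu|}<\frac{q-n-1+\dim L}q\quad\text{for every proper subspace }L.
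\end{equation}
If some $\mu(L)/|\mu|$ lies strictly between the two bounds, then the usual functional is unbounded above. We know of no earlier general existence theorem in this situation.

Our starting point is the following non-collapsing estimate. Here $\bC_q(K,\cdot)$ is $\tC_q(K,\cdot)$ normalized to have total mass one, and $\|\cdot\|$ is the total variation norm.

\begin{lem}\label{lem:nc}
Let $q>n$ and let $\mu$ be an even probability measure on $\Sn$. Suppose that every proper subspace $V$ with $q\mu(V)=\dim V$ contains a subspace $L$ with $q\mu(L)>\dim L$. Then there are $\varepsilon,C>0$ such that
\[
\frac{\max_{\Sn}h_K}{\min_{\Sn}h_K}\le C\quad\text{for all }K\in\cK_e\text{ with }\|\bC_q(K,\cdot)-\mu\|\le\varepsilon .
\]
\end{lem}

Thus a strict violation of \eqref{eq:smi} does not destroy compactness. What it changes is the topology of the problem. Let $q>n+1$. We call a nonzero subspace $L$ \emph{heavy} if $q\mu(L)\geq|\mu|\dim L$, and \emph{strictly heavy} if this inequality is strict. The whole space is strictly heavy. Let
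\[
\cM_q(\mu)=\{M_1,\dots,M_m\}
\]
be the family of heavy subspaces that are minimal under inclusion. We say that $\mu$ is \emph{$q$-regular} if every $M_a$ is strictly heavy. By Lemma \ref{lem:finite}, the family $\cM_q(\mu)$ is finite, and a given $\mu$ is $q$-regular for all $q$ outside a discrete set.

For any finite family $\cM=\{M_1,\dots,M_m\}$ of nonzero subspaces and $I\subset\{1,\dots,m\}$, put $L_I=\sum_{a\in I}M_a$. Let $\Delta(\cM)$ be the simplicial complex whose simplices are the nonempty sets $I$ with $L_I\neq\R^{n+1}$. The empty complex is regarded as not contractible.

We can now state our results.

\begin{theo}\label{thm:main}
Let $q>n+1$, and let $\mu$ be a nonzero finite even Borel measure on $\Sn$ that is $q$-regular.
\begin{enumerate}[(i)]
\item If $\Delta(\cM_q(\mu))$ is not contractible, then $\mu=\tC_q(K,\cdot)$ for some $K\in\cK_e$. This applies in each of the following cases:
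\begin{enumerate}[(a)]
\item the sum of $(-1)^{|I|}$ over all $I$ with $L_I=\R^{n+1}$ is nonzero;
\item $q\mu(\{\pm u\})>|\mu|$ for $n+1$ linearly independent unit vectors $u$;
\item $n\le2$ and $M_1+\dots+M_m=\R^{n+1}$.
\end{enumerate}
\item Suppose that $L=M_1+\dots+M_m\neq\R^{n+1}$. Then there is an even measure $\mu'$ with $|\mu'|=|\mu|$ and $\cM_q(\mu')=\cM_q(\mu)$, equal to $\mu$ on $L$ and absolutely continuous outside $L$, which is not of the form $\tC_q(K,\cdot)$ with $K\in\cK_e$.
\end{enumerate}
\end{theo}

In $\R^2$ and $\R^3$, therefore, all $q$-regular measures with a given family $\cM_q$ admit solutions if and only if that family spans the space. In the plane this means that the number of heavy lines is different from one. The next theorem shows that the problem for $q>n+1$ cannot have an answer of the kind known for $0<q\le n+1$.

\begin{theo}\label{thm:no}
Let $q>n+1$, let $L$ be a proper subspace, and let
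\[
\frac{\dim L}q<a<\frac{q-n-1+\dim L}q .
\]
There are two even probability measures which give mass $a$ to every proper subspace containing $L$ and mass zero to every other proper subspace, and exactly one of which is of the form $\tC_q(K,\cdot)$ with $K\in\cK_e$.

Hence no condition on the numbers $\mu(V)/|\mu|$, with $V$ a subspace, is both necessary and sufficient. In particular, \eqref{eq:hp} is not sufficient.
\end{theo}

For $p<0$, Zhu \cite{Zhu15,Zhu17} solved the $L_p$ Minkowski problem for discrete measures without essential subspaces. A pair of antipodal atoms spans an essential subspace, so this excludes every even measure. For even discrete measures we obtain a necessary and sufficient condition.

\begin{theo}\label{thm:disc}
Let $p<0$ and $q>n$. An even measure $\mu$ on $\Sn$ with finite support equals $\tC_{p,q}(P,\cdot)$ for some origin-symmetric polytope $P$ if and only if its support spans $\R^{n+1}$. The same holds for $p=0$ if $q\mu(\{\pm u\})>|\mu|$ for every $u\in\supp\mu$.
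\end{theo}

Taking $q=n+1$ settles the even discrete $L_p$ Minkowski problem for all $p<0$, including the centro-affine exponent $p=-n-1$.

We return to capillary bodies. Let $\theta\in(0,\frac\pi2)$ and $S_\theta=\{u\in\Sn:u_{n+1}\geq\cos\theta\}$, and let $E_{n+1}$ be the pole of $S_\theta$. A function or measure on $S_\theta$ is called even if it is invariant under $(u',u_{n+1})\mapsto(-u',u_{n+1})$. An \emph{even weak solution} of the capillary problem for $\mu$ is a body
\[
\widehat\Sigma=\{x: x_{n+1}\geq0,\ \langle x,u\rangle\le h(u)\text{ for all }u\in S_\theta\},
\]
with $h$ positive, continuous and even, such that the integral \eqref{eq:def} over $\partial\widehat\Sigma\cap\{x_{n+1}>0\}$ equals $\mu(\omega)$ for all Borel sets $\omega\subset S_\theta$. For a smooth strictly convex capillary hypersurface, this is Eq.~\eqref{eq:pde} on $S_\theta$ with $d\mu=f\,du/(n+1)$.

\begin{theo}\label{thm:cap}
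Let $\theta\in(0,\frac\pi2)$, and let $\mu$ be a finite even Borel measure on $S_\theta$ whose support spans $\R^{n+1}$. The capillary problem has an even weak solution in each of the following cases.
\begin{enumerate}[(i)]
\item $p=0$, $q>n+1$, and the minimal members of the class of heavy subspaces containing $E_{n+1}$ are strictly heavy and form a family $\cM$ for which $\Delta(\cM)$ is not contractible.
\item $p<0$, $q>n$, the support of $\mu$ is finite, and $\mu(\{E_{n+1}\})=0$.
\end{enumerate}
\end{theo}

\begin{rem}
We do not characterize all dual curvature measures for $q>n+1$. When the complex is contractible, Theorem \ref{thm:no} shows that the answer can depend on more than the masses of subspaces. For $n\geq3$, a spanning family can have a contractible complex, and neither part of Theorem \ref{thm:main} applies to it. The regularity assumption cannot be omitted. Indeed, let $q\geq n+2$, and give mass $1/q$ to each of $n$ coordinate axes and mass $(q-n)/q$ to the last one. Then the complex is a sphere, but \eqref{eq:hp} fails.
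\end{rem}

The case $\cM_q(\mu)=\{\R^{n+1}\}$ is condition \eqref{eq:smi}. It can be treated by maximization as in \cite{BLYZ13,BLYZZ19}, and we claim no novelty for it. In the other cases we argue through the topology of the superlevel sets of the functional. Mapping such sets to a complex of concentration patterns is an idea from the min-max theory of Liouville type equations \cite{DM08,CM12}. For Minkowski problems, a topological argument on the space of ellipsoids was introduced by Guang, Li and Wang \cite{GLW22}, who treated positive densities and $p<-n-1$.

The paper is organized in the following way. Section \ref{sec2} contains the facts we need about dual curvature measures and heavy subspaces. In Section \ref{sec3}, we describe the limits of collapsing bodies after normalization by their John ellipsoids. This description gives the non-collapsing estimate in Section \ref{sec4}. The four theorems are proved in Section \ref{sec5}.

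\section{Basics of dual curvature measures}\label{sec2}
Throughout, $q>n$ and $B$ is the closed unit ball. We fix a closed subgroup $G\subset O(n+1)$ containing $-\mathrm{Id}$, and write $\cK_G$ for the set of $G$-invariant members of $\cK_e$. Only Theorem \ref{thm:cap} needs a group other than $\{\pm\mathrm{Id}\}$.

Let $\|\cdot\|_K$ be the norm with unit ball $K\in\cK_e$. For almost every $x\in\R^{n+1}$, let $\nu_K(x)$ be the unit vector in the direction of the gradient of $\|\cdot\|_K$ at $x$. This extends the Gauss map. In polar coordinates,
\begin{equation}\label{eq:cone}
\tC_q(K,\omega)=\frac q{n+1}\int_{\{x\in K:\ \nu_K(x)\in\omega\}}|x|^{q-n-1}\,dx .
\end{equation}
We put $\tV_q(K)=\tC_q(K,\Sn)$. We have $d\tC_{p,q}=h_K^{-p}d\tC_q$, and $\tC_{p,q}$ is homogeneous of degree $q-p$ in $K$. So for $p\le0$ it is enough to prescribe $\tC_{p,q}$ up to a positive factor.

The inequality $\langle x,u\rangle\le h_K(u)\|x\|_K$ is an equality for $u=\nu_K(x)$. Hence, if $\Omega\subset\Sn$ is closed and $\nu_K\in\Omega$ almost everywhere, continuity gives
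\begin{equation}\label{eq:gauge}
\|x\|_K=\max_{u\in\Omega}\frac{\langle x,u\rangle}{h_K(u)}\quad\text{for all }x .
\end{equation}
In particular, $\Omega$ spans $\R^{n+1}$.

For an even function $\varphi\in C(\Sn)$, define the Wulff shape
\[
[\varphi]=\{x:\langle x,u\rangle\le e^{\varphi(u)}\text{ for all }u\in\Sn\}.
\]
We shall use three known facts.

\begin{enumerate}[(F1)]
\item We have $\log h_{[\varphi]}\le\varphi$, with equality almost everywhere for the surface area measure of $[\varphi]$ \cite[Sec.~7.5]{S14}.
\item The measure $\tC_q(K,\cdot)$ depends weakly continuously on $K$. For even $\varphi,v\in C(\Sn)$,
\[
\frac d{dt}\Big|_{t=0}\tV_q([\varphi+tv])=q\int_{\Sn}v\,d\tC_q([\varphi],\cdot).
\]
See \cite[Secs.~3 and 4]{HLYZ16}.
\item Let $K_1$ be an origin-symmetric convex body in $\R^i$, and let $y$ be uniformly distributed in $K_1$. For every subspace $L\subset\R^i$, the probability that $\nu_{K_1}(y)\in L$ is at most $\dim L/i$. This is the subspace concentration inequality for cone-volume measures \cite{BLYZ13}.
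\end{enumerate}

For a $G$-invariant probability measure $\mu$ and $q>n+1$, let $\cM_q^G(\mu)$ be the family of minimal members of the class of $G$-invariant heavy subspaces. Put
\[
\delta(L)=q\mu(L)-\dim L .
\]

\begin{lem}\label{lem:finite}
Let $\mu$ be a $G$-invariant probability measure.
\begin{enumerate}[(i)]
\item For each $Q<\infty$, the union of the families $\cM^G_q(\mu)$ over $n+1<q\le Q$ is finite. In particular, only finitely many of these $q$ admit a member of $\cM_q^G(\mu)$ that is not strictly heavy.
\item If all members of $\cM^G_q(\mu)$ are strictly heavy, then $\delta(L_I)>0$ for every nonempty $I$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose that $N_j\in\cM^G_{q_j}(\mu)$ are distinct subspaces of the same dimension $i$, with $q_j\to q$. Among the invariant subspaces contained in infinitely many $N_j$, choose one of largest dimension and call it $W$. Discard those $N_j$ that do not contain $W$. Since the $N_j$ are distinct, $\dim W<i$.

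A unit vector $u\notin W$ lies in only finitely many $N_j$, because otherwise $W+\spn(Gu)$ would contradict the choice of $W$. Dominated convergence gives $\mu(N_j)\to\mu(W)$, and so $q\mu(W)\geq i>\dim W$. Thus $W\neq\{0\}$, and $W$ is heavy for the exponent $q_j$ when $j$ is large. This contradicts the minimality of $N_j$. The second assertion follows because each member $M$ has $\delta(M)=0$ for only one $q$.

(ii) Let $L$ be invariant and $M_a\not\subset L$. Minimality gives $\delta(L\cap M_a)\le0$. Since $L+M_a$ contains $L\cup M_a$,
\[
\delta(L+M_a)\geq\delta(L)+\delta(M_a)-\delta(L\cap M_a)>\delta(L).
\]
The claim follows by induction, starting from $L=\{0\}$.
\end{proof}

The next lemma is a standard observation on geometric lattices (cf.\ \cite{F66}).

\begin{lem}\label{lem:sphere}
Let $W$ be a subspace that is strictly contained in every member of a finite family $\cM$. If the members of dimension $\dim W+1$ span $\R^{n+1}$, then $\Delta(\cM)$ is not contractible.
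\end{lem}

\begin{proof}
Put $r=n+1-\dim W$. If $r=1$, the complex is empty. Otherwise, number the members so that $M_1/W,\dots,M_r/W$ are independent lines. The nonempty proper subsets of $\{1,\dots,r\}$ then form an $(r-2)$-sphere in $\Delta(\cM)$.

Let $\mathcal O$ be the complex whose simplices are the chains of subspaces $L_I$, where $I$ runs over the simplices of $\Delta(\cM)$. Its dimension is at most $r-2$. The assignment $I\mapsto L_I$ is a simplicial map from the barycentric subdivision of $\Delta(\cM)$ to $\mathcal O$, and it is injective on the subdivided sphere. The fundamental cycle of that sphere is therefore sent to a nonzero reduced $(r-2)$-cycle. This cycle is not a boundary, since $\mathcal O$ has no $(r-1)$-simplices. Hence $\widetilde H_{r-2}(\Delta(\cM))\neq0$.
\end{proof}

\section{A John ellipsoid limit theorem}\label{sec3}
By John's theorem \cite[Chap.~10]{S14}, each $K\in\cK_e$ contains a unique ellipsoid of maximal volume. We write it as $A_KB$ with $A_K$ symmetric and positive definite. Then
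\begin{equation}\label{eq:john}
|A_Ku|\le h_K(u)\le\sqrt{n+1}\,|A_Ku| .
\end{equation}
If $K\in\cK_G$, uniqueness shows that $A_K$ commutes with $G$.

Suppose that $A$ is symmetric and positive definite with operator norm one. Then $|\langle y,e\rangle|\le|Ay|\le|y|$ for some unit vector $e$. As $q-n-1>-1$, the functions $|Ay|^{q-n-1}$ are bounded in $L^r(\sqrt{n+1}\,B)$ for some $r>1$, uniformly in $A$. Moreover,
\begin{equation}\label{eq:vol}
C^{-1}\det A\le\tV_q(AB)\le C\det A,\qquad C=C(n,q).
\end{equation}

We call a sequence $K_j\in\cK_e$ \emph{normalized} if the matrices $A_j=A_{K_j}$ have operator norm one, $A_j\to A$, and $\tK_j=A_j^{-1}K_j$ converges to some $\tK\in\cK_e$. By Blaschke's selection theorem, every sequence has a subsequence that is normalized after dilations.

Put $V=\ker A$. Then $\dim V\le n$, and the range of $A$ is $V^\perp$. If $V=\{0\}$, then $K_j\to A\tK\in\cK_e$. Otherwise we say that the sequence \emph{collapses} along $V$. When all $K_j$ belong to $\cK_G$, the subspace $V$ is $G$-invariant.

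For an invertible matrix $T$, write $\widehat Tu=Tu/|Tu|$. Define
\[
\tmu_j=(\widehat A_j)_*\bC_q(K_j,\cdot).
\]

\begin{lem}\label{lem:limit}
For a normalized sequence, $\tmu_j$ converges weakly to the distribution $\tmu$ of $\nu_{\tK}(y)$, where $y$ is a random point of $\tK$ with density proportional to $|Ay|^{q-n-1}$.
\end{lem}

\begin{proof}
Since $\|y\|_{\tK_j}=\|A_jy\|_{K_j}$, we have $\nu_{\tK_j}(y)=\widehat A_j\nu_{K_j}(A_jy)$. By \eqref{eq:cone}, for every $\phi\in C(\Sn)$,
\[
\int\phi\,d\tmu_j=\frac{\int_{\tK_j}\phi(\nu_{\tK_j}(y))\,|A_jy|^{q-n-1}dy}{\int_{\tK_j}|A_jy|^{q-n-1}dy}.
\]
The gradients of a convergent sequence of convex functions converge almost everywhere. The weights converge almost everywhere and are uniformly integrable. So we may pass to the limit.
\end{proof}

\begin{theo}\label{thm:limit}
Let $K_j$ be a normalized sequence that collapses along $V$. Let $W\subset V$ be a subspace such that $A_jW$ converges to a subspace $\Lambda$, and suppose that $\tmu$ is concentrated on $\Lambda\cup V^\perp$. Then
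\[
W=V,\qquad \Lambda\cap V^\perp=\{0\},\qquad\tmu(\Lambda)=\frac{\dim V}q,
\]
and $\limsup_j\bC_q(K_j,L)\le\dim L/q$ for every subspace $L\subset V$.
\end{theo}

\begin{proof}
The density in Lemma \ref{lem:limit} is positive almost everywhere on $\tK$. Hence $\nu_{\tK}\in\Lambda\cup V^\perp$ almost everywhere, and $\Lambda+V^\perp=\R^{n+1}$ by \eqref{eq:gauge}. Since $\dim\Lambda=\dim W\le\dim V$, we obtain $W=V$ and
\[
\R^{n+1}=\Lambda\oplus V^\perp=V\oplus\Lambda^\perp .
\]

Put $i=\dim V$, and write $y=y_1+y_2$ with $y_1\in V$ and $y_2\in\Lambda^\perp$. Vectors of $\Lambda$ are orthogonal to $y_2$, and vectors of $V^\perp$ are orthogonal to $y_1$. Therefore \eqref{eq:gauge} gives
\[
\|y\|_{\tK}=\max\{\|y_1\|_1,\|y_2\|_2\}
\]
for a norm $\|\cdot\|_1$ on $V$ and a norm $\|\cdot\|_2$ on $\Lambda^\perp$. Up to a null set, $\nu_{\tK}(y)\in\Lambda$ exactly when $\|y_1\|_1>\|y_2\|_2$.

Let $y$ be the random point of Lemma \ref{lem:limit}. Since $Ay=Ay_2$, the components $y_1$ and $y_2$ are independent, and $y_1$ is uniformly distributed in the unit ball $K_1$ of $\|\cdot\|_1$. By homogeneity, $\|y_1\|_1$ and $\|y_2\|_2$ have the distribution functions $t^i$ and $t^{q-i}$ on $[0,1]$. Consequently,
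\begin{equation}\label{eq:fraction}
\tmu(\Lambda)=\int_0^1it^{i-1}\,t^{q-i}\,dt=\frac iq .
\end{equation}

The direction of $y_1$ is independent of the pair $(\|y_1\|_1,y_2)$. When $\|y_1\|_1>\|y_2\|_2$, the orthogonal projection of $\nu_{\tK}(y)$ to $V$ is a positive multiple of $\nu_{K_1}(y_1)$. It follows from (F3) and \eqref{eq:fraction} that
\[
\tmu(\Lambda')\le\frac iq\cdot\frac{\dim\Lambda'}i=\frac{\dim\Lambda'}q\quad\text{for every subspace }\Lambda'\subset\Lambda .
\]

Finally, let $L\subset V$. Pass to a subsequence which realizes the upper limit and along which $A_jL\to\Lambda'\subset\Lambda$. We have $\bC_q(K_j,L)=\tmu_j(A_jL)$. Every closed neighborhood of $\Lambda'\cap\Sn$ eventually contains $A_jL\cap\Sn$. By weak convergence, the upper limit is at most $\tmu(\Lambda')$.
\end{proof}

\section{A non-collapsing estimate for dual curvature measures}\label{sec4}
We first prove a sequential form of Lemma \ref{lem:nc}.

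\begin{lem}\label{lem:seq}
Let $K_j$ be a normalized sequence that collapses along $V$, and suppose that $\|\bC_q(K_j,\cdot)-\mu\|\to0$. Then $q\mu(V)=\dim V$, and $q\mu(L)\le\dim L$ for every subspace $L\subset V$.
\end{lem}

\begin{proof}
The convergence in total variation shows that $(\widehat A_j)_*\mu\to\tmu$ weakly. After passing to a subsequence, $A_jV\to\Lambda$. If $u\in V$, then $\dist(\widehat A_ju,\Lambda)\to0$. If $u\notin V$, then $\widehat A_ju\to Au/|Au|\in V^\perp$.

Hence $\tmu$ is the sum of a measure of mass $\mu(V)$ on $\Lambda$ and a measure of mass $1-\mu(V)$ on $V^\perp$. Theorem \ref{thm:limit} with $W=V$ gives $\mu(V)=\tmu(\Lambda)=\dim V/q$. It also gives the second assertion, because $\bC_q(K_j,L)\to\mu(L)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nc}]
If the estimate fails, there is a normalized sequence with $\bC_q(K_j,\cdot)\to\mu$ in total variation and $\max h_{K_j}/\min h_{K_j}\to\infty$. By \eqref{eq:john}, it collapses along a proper subspace $V$. Lemma \ref{lem:seq} shows that $V$ violates the hypothesis.
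\end{proof}

\section{Proofs of the main theorems}\label{sec5}
\subsection{A general existence theorem}
In this subsection, $\mu$ is a $G$-invariant probability measure, and we are in one of two cases.

\begin{enumerate}[(A)]
\item $p=0$, $q>n+1$, $\cM=\cM^G_q(\mu)$, and every member of $\cM$ is strictly heavy.
\item $p<0$, $q>n$, the set $U=\supp\mu$ is finite, and $\cM$ is the family of minimal members of the class of $G$-invariant subspaces of positive mass.
\end{enumerate}

In case (B), each member of $\cM$ has the form $\spn(Gu)$ with $u\in U$. So $\cM=\{M_1,\dots,M_m\}$ is finite in both cases. We write $\Delta=\Delta(\cM)$.

\begin{theo}\label{thm:gen}
If $\Delta$ is not contractible, then $\mu=\tC_{p,q}(K,\cdot)$ for some $K\in\cK_G$.
\end{theo}

Let $X$ be the Banach space of continuous $G$-invariant functions on $\Sn$. For $\varphi\in X$, set
\[
J(\varphi)=\frac1q\log\tV_q([\varphi])-\mathcal E(\varphi),\qquad
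\mathcal E(\varphi)=\begin{cases}\int\varphi\,d\mu,&p=0,\\[2pt] \frac1p\log\int e^{p\varphi}d\mu,&p<0.\end{cases}
\]
The functional $J$ is Lipschitz, and it is unchanged when a constant is added to $\varphi$. By (F2), it is G\^ateaux differentiable, with
\[
DJ(\varphi)=\bC_q([\varphi],\cdot)-\mu_\varphi,\qquad\mu_\varphi=\frac{e^{p\varphi}\mu}{\int e^{p\varphi}d\mu},
\]
and $\varphi\mapsto DJ(\varphi)[v]$ is continuous for each fixed $v\in X$. The signed measure $DJ(\varphi)$ is $G$-invariant, so its norm in $X^*$ is its total variation.

For $K\in\cK_G$, write $J(K)=J(\log h_K)$. Put $\pi\varphi=\log h_{[\varphi]}$. The map $\pi$ is $1$-Lipschitz, since it is monotone and commutes with the addition of constants. By (F1),
\begin{equation}\label{eq:retract}
J(\pi\varphi)\geq J(\varphi).
\end{equation}

\begin{lem}\label{lem:deform}
Suppose that no $K\in\cK_G$ satisfies $\tC_{p,q}(K,\cdot)=\mu$. Then there are $\varepsilon_0>0$ and a continuous map $\Theta:[0,1]\times\cK_G\to\cK_G$ such that
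\[
\Theta_0(K)=K,\qquad J(\Theta_t(K))\geq J(K)+\varepsilon_0t .
\]
\end{lem}

\begin{proof}
Let $O=\{\varphi\in X:\max|\varphi-\pi\varphi|<3\}$. We claim that $\inf_O\|DJ\|>0$.

Suppose that $\varphi_j\in O$ and $\|DJ(\varphi_j)\|\to0$. After adding constants and passing to a subsequence, $K_j=[\varphi_j]$ is normalized and $\mu_{\varphi_j}\to\mu_\infty$ in total variation. Indeed, these measures equal $\mu$ in case (A), and they live on the finite set $U$ in case (B). Thus $\bC_q(K_j,\cdot)\to\mu_\infty$ in total variation.

Assume that $K_j$ collapses along $V$. By Lemma \ref{lem:seq},
\[
\mu_\infty(V)=\frac{\dim V}q\in(0,1).
\]
In case (A), the invariant subspace $V$ is heavy, so it contains some $M_a$. This $M_a$ is strictly heavy, contrary to Lemma \ref{lem:seq}. In case (B), the set $U\cap V$ is nonempty. By \eqref{eq:john} and the definition of $O$, we have $\varphi_j\to-\infty$ on $U\cap V$, while $\varphi_j$ stays bounded on $U\setminus V$. Since $p<0$, this gives $\mu_\infty(V)=1$, again a contradiction.

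Hence $K_j\to K\in\cK_G$ and $\bC_q(K,\cdot)=\mu_\infty$. In case (A), a dilate of $K$ is a solution. In case (B), the functions $\varphi_j$ are uniformly bounded, so every point of $U$ is an atom of $\mu_\infty$. For large $j$ it is then an atom of $\bC_q(K_j,\cdot)$, and (F1) gives $\varphi_j=\log h_{K_j}$ on $U$. Therefore $\mu_\infty$ is proportional to $h_K^p\mu$, and a dilate of $K$ is a solution in this case too. This proves the claim.

Choose $\varepsilon_0>0$ with $\|DJ\|\geq2\varepsilon_0$ on $O$. For each $\varphi\in O$ there is $v\in X$ with $\max|v|\le1$ and $DJ(\varphi)[v]>\varepsilon_0$. The same $v$ works in a neighborhood of $\varphi$. A locally Lipschitz partition of unity gives a locally Lipschitz vector field $Z:O\to X$ such that
\[
\max|Z(\varphi)|\le1,\qquad DJ(\varphi)[Z(\varphi)]\geq\varepsilon_0 .
\]

Let $\varphi_t$ be the integral curve of $Z$ with $\varphi_0=\log h_K$. Since $\pi\varphi_0=\varphi_0$, the closed unit ball of $X$ centered at $\varphi_0$ lies in $O$. Hence $\varphi_t$ exists for $0\le t\le1$ and depends continuously on $(t,K)$. As $J$ is Lipschitz and G\^ateaux differentiable, the chain rule applies along this curve, and $J(\varphi_t)\geq J(K)+\varepsilon_0t$. By \eqref{eq:retract}, we may take $\Theta_t(K)=[\varphi_t]$.
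\end{proof}

Next we show that a body on which $J$ is large is thin along some member of $\cM$. Put
\[
s_a(K)=\frac{\max_{M_a\cap\Sn}h_K}{\max_{\Sn}h_K},\qquad1\le a\le m .
\]
In case (A), the proof uses the entropy estimate of \cite{BLYZ13}.

\begin{lem}\label{lem:thin}
For every $\varepsilon>0$ there is $T$ such that $K\in\cK_G$ and $J(K)>T$ imply $\min_as_a(K)<\varepsilon$.
\end{lem}

\begin{proof}
Let $K_j\in\cK_G$ be a normalized sequence with $J(K_j)\to\infty$. By \eqref{eq:john}, it suffices to show that $V=\ker A$ contains some $M_a$.

In case (B), $\tV_q(K_j)$ is bounded above, so $\min_Uh_{K_j}\to0$. Hence $V$ is an invariant subspace that meets $U$, and it contains some $M_a$.

In case (A), let $\lambda_1^j\le\dots\le\lambda_{n+1}^j=1$ be the eigenvalues of $A_j$, and put
\[
t_i^j=\log\frac{\lambda_{i+1}^j}{\lambda_i^j}\geq0,\qquad1\le i\le n .
\]
Pass to a subsequence along which orthonormal eigenvectors converge to $e_1,\dots,e_{n+1}$, and each $t_i^j$ either stays bounded or tends to infinity. Let $V_i=\spn\{e_1,\dots,e_i\}$. If $t_i^j\to\infty$, then $V_i\subset V$. In that event $V_i$ is also $G$-invariant, being a limit of sums of eigenspaces of $A_j$.

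Given $\eta>0$, choose $\rho\in(0,1)$ so that the sets $N_i=\{u\in\Sn:\dist(u,V_i)\le\rho\}$ satisfy $\mu(N_i)\le\mu(V_i)+\eta$ for $1\le i\le n$. Put $N_0=\emptyset$ and $N_{n+1}=\Sn$. For large $j$ and $u\in N_i\setminus N_{i-1}$, we have $h_{K_j}(u)\geq|A_ju|\geq\rho\lambda_i^j/2$. Since the sets $N_i$ increase with $i$,
\[
\log h_{K_j}\geq\log\frac\rho2-\sum_{i=1}^nt_i^j\,\mathbf 1_{N_i}.
\]
By \eqref{eq:vol}, $\log\tV_q(K_j)\le C-\sum_iit_i^j$. Therefore
\[
J(K_j)\le C_\eta+\sum_{i=1}^n\Big(\mu(V_i)+\eta-\frac iq\Big)t_i^j .
\]
Since $J(K_j)\to\infty$ and $\eta$ is arbitrary, some index $i$ has $t_i^j\to\infty$ and $\mu(V_i)\geq i/q$. Then $V_i$ is an invariant heavy subspace of $V$, and it contains some $M_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Suppose that there is no solution, and let $\Theta$ be given by Lemma \ref{lem:deform}. We show that $\Delta$ is contractible. We realize $\Delta$ inside the standard simplex of $\R^m$.

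\emph{Step 1: a map from a superlevel set to $\Delta$.} Choose $\varepsilon>0$ so small that the following hold for all $I$.
\begin{itemize}
\item If $L_I=\R^{n+1}$, every unit vector is a sum $\sum_{a\in I}v_a$ with $v_a\in M_a$ and $\sum|v_a|\le1/\varepsilon$.
\item If $M_a\not\subset L_I$, then $M_a$ contains a unit vector at distance at least $\varepsilon$ from $L_I$.
\end{itemize}
Let $T$ be given by Lemma \ref{lem:thin}, and let $\mathcal U=\{K\in\cK_G:J(K)>T\}$.

For $K\in\mathcal U$, the set $I=\{a:s_a(K)<\varepsilon\}$ is nonempty. Moreover $L_I\neq\R^{n+1}$, since otherwise the first property and the sublinearity of $h_K$ would give $\max h_K<\max h_K$. Thus
\[
\beta(K)=\frac{\big((\varepsilon-s_1(K))_+,\dots,(\varepsilon-s_m(K))_+\big)}{\sum_a(\varepsilon-s_a(K))_+}
\]
defines a continuous map $\beta:\mathcal U\to\Delta$. Iterating $\Theta_1$ shows that $\mathcal U$ is nonempty, and hence so is $\Delta$.

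\emph{Step 2: a map from $\Delta$ to the superlevel set.} Each $z\in\Delta$ can be written uniquely as $z=\sum_{k=1}^rt_kb_{I_k}$. Here $I_1\subsetneq\dots\subsetneq I_r$ are simplices of $\Delta$ with barycenters $b_{I_k}$, and $t_k>0$, $\sum t_k=1$. Let $P_k$ be the orthogonal projection onto $L_{I_k}$. For $\tau>0$, define
\[
A_z=\exp\Big(-\tau\sum_kt_kP_k\Big),\qquad E(z)=A_zB .
\]
The map $E:\Delta\to\cK_G$ is continuous. The subspaces $L_{I_k}$ are nested and proper, so $A_z$ has operator norm one, and
\begin{equation}\label{eq:ell}
\dist(u,L_{I_r})\le h_{E(z)}(u)\le\exp\Big(-\tau\sum_kt_k\mathbf 1_{L_{I_k}}(u)\Big),\qquad u\in\Sn .
\end{equation}
By \eqref{eq:vol}, $\log\tV_q(E(z))\geq-\tau\sum_kt_k\dim L_{I_k}-C$.

In case (A), this and \eqref{eq:ell} give
\[
J(E(z))\geq\frac\tau q\sum_kt_k\,\delta(L_{I_k})-C,
\]
and the finitely many numbers $\delta(L_I)$ are positive by Lemma \ref{lem:finite}(ii). In case (B), $h_{E(z)}=e^{-\tau}$ on $L_{I_1}\cap\Sn$, and this set contains a point of $U$. So $\mathcal E(\log h_{E(z)})\le-\tau+C$, and
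\[
J(E(z))\geq\tau\Big(1-\frac nq\Big)-C .
\]
In both cases we can fix $\tau$ so large that $E(\Delta)\subset\mathcal U$.

\emph{Step 3: $\beta\circ E$ is homotopic to the identity.} Suppose that $s_a(E(z))<\varepsilon$. The first inequality in \eqref{eq:ell} and the choice of $\varepsilon$ imply $M_a\subset L_{I_r}$. Hence $z$ and $\beta(E(z))$ both lie in the simplex $\{a:M_a\subset L_{I_r}\}$ of $\Delta$. The straight-line homotopy between them stays in $\Delta$.

\emph{Step 4: $E$ is null-homotopic in $\mathcal U$.} The Minkowski combinations $H(z,t)=(1-t)E(z)+tB$, $0\le t\le1$, form a compact subset of $\cK_G$, on which $J$ is bounded below. For a large integer $N$, the iterate $\Theta_1^N$ maps this set into $\mathcal U$. Then $\Theta_1^N\circ H$ is a homotopy in $\mathcal U$ from $\Theta_1^N\circ E$ to a constant map. Since $\Theta$ does not decrease $J$, the maps $E$ and $\Theta_1^N\circ E$ are also homotopic in $\mathcal U$.

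By Steps 3 and 4, the identity map of $\Delta$ is null-homotopic. This contradicts the hypothesis.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (i) and Theorem \ref{thm:disc}}
Take $G=\{\pm\mathrm{Id}\}$ and normalize $|\mu|=1$. The first assertion of Theorem \ref{thm:main}(i) is case (A) of Theorem \ref{thm:gen}. We check the three criteria.

The sum of $(-1)^{|I|}$ over all subsets of $\{1,\dots,m\}$ is zero. So the sum in (a) is the reduced Euler characteristic of $\Delta$, which vanishes when $\Delta$ is contractible.

In case (b), the lines in $\cM_q(\mu)$ span $\R^{n+1}$, and Lemma \ref{lem:sphere} applies with $W=\{0\}$.

In case (c), there are three possibilities. If $\cM_q(\mu)=\{\R^{n+1}\}$, then $\Delta$ is empty. If all members are lines, we are in case (b). Otherwise $n=2$ and some member is a proper plane. By minimality it contains no other member, so it is an isolated vertex of $\Delta$. There is a second vertex because the family spans. Hence $\Delta$ is disconnected.

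We turn to Theorem \ref{thm:disc}. Necessity follows from \eqref{eq:gauge}. Suppose that $U=\supp\mu$ spans $\R^{n+1}$. For $p<0$, the family $\cM$ in case (B) consists of the lines through the points of $U$. For $p=0$, the hypothesis forces $q>n+1$ and makes each of these lines strictly heavy. Every heavy subspace contains one of them, so we are in case (A) with the same family. In both cases, Lemma \ref{lem:sphere} and Theorem \ref{thm:gen} give a solution. It is a polytope by \eqref{eq:gauge}.\qed

\subsection{Proof of Theorem \ref{thm:main} (ii)}
Normalize $|\mu|=1$. We keep the mass on $L$ and spread the remaining mass over many scales near $L$. Let $\sigma$ be the uniform probability measure on $\Sn$. For $u=v+w$ with $v\in L$ and $w\in L^\perp$, put $T_tu=v+e^{-t}w$. Define
\[
\sigma_j=\frac1j\int_j^{2j}(\widehat T_t)_*\sigma\,dt,\qquad\mu_j=\mu|_L+(1-\mu(L))\,\sigma_j .
\]
Each $\sigma_j$ is even and absolutely continuous. So $\mu_j(N)=\mu(N\cap L)$ for every proper subspace $N$. If such an $N$ is heavy for $\mu_j$, then $N\cap L$ is heavy for $\mu$, and $N$ contains some $M_a$. Since $\mu_j$ and $\mu$ agree on $L$, it follows that $\cM_q(\mu_j)=\cM_q(\mu)$.

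We claim that $\mu'=\mu_j$ admits no solution for large $j$. Otherwise, along a subsequence, $\mu_j=\bC_q(K_j,\cdot)$ for a normalized sequence $K_j$. The measures $\mu_j$ converge weakly to a measure concentrated on $L$. By (F2) and \eqref{eq:gauge}, the bodies $K_j$ cannot converge in $\cK_e$. So they collapse along some $V$.

Put $W=L\cap V$, and assume after passing to a subsequence that $A_jW\to\Lambda$. As in Lemma \ref{lem:seq}, the restriction $\mu|_W$ contributes to $\tmu$ a measure of mass $\mu(W)$ on $\Lambda$, and $\mu|_{L\setminus W}$ contributes a measure on $V^\perp$. To find the contribution of $\sigma_j$, we follow the direction of
\[
A_jT_tu=A_jv+e^{-t}A_jw,\qquad j\le t\le2j .
\]

{\em Case 1:} $L\not\subset V$. For $\sigma$-almost every $u$ we have $v\notin V$. Then $A_jT_tu\to Av\neq0$, uniformly for $t\geq j$. Thus $\sigma_j$ contributes a measure on $V^\perp$.

Theorem \ref{thm:limit} now gives $V=W\subset L$ and $\mu(V)=\tmu(\Lambda)=\dim V/q$. Hence $V$ is heavy and contains some $M_a$. The last assertion of Theorem \ref{thm:limit} gives $\mu(M_a)\le\dim M_a/q$, contrary to $q$-regularity.

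{\em Case 2:} $L\subset V$, so that $W=L$. Since $V\neq\R^{n+1}$, we have $L^\perp\not\subset V$. Hence, for $\sigma$-almost every $u$, we have $v\neq0$ and $A_jw\to Aw\neq0$. Fix such a $u$ and put
\[
t_j=\log\frac{|A_jw|}{|A_jv|}.
\]
For $t\le t_j-\sqrt j$, the direction of $A_jT_tu$ is within $2e^{-\sqrt j}$ of that of $A_jw$, which converges to a point of $V^\perp$. For $t\geq t_j+\sqrt j$, it is within $2e^{-\sqrt j}$ of $A_jL$, which converges to $\Lambda$. The remaining values of $t$ occupy a fraction at most $2/\sqrt j$ of $[j,2j]$. By bounded convergence,
\[
\int\dist(\,\cdot\,,\Lambda\cup V^\perp)\,d(\widehat A_j)_*\sigma_j\to0 .
\]
Therefore $\tmu$ is concentrated on $\Lambda\cup V^\perp$. Theorem \ref{thm:limit} gives $\mu(M_1)\le\dim M_1/q$, which again contradicts $q$-regularity.\qed

\subsection{Proof of Theorem \ref{thm:no}}
Put $i=\dim L$, and write $x=x'+x''$ with $x'\in L$ and $x''\in L^\perp$. For $r>0$ and $\varepsilon\geq0$, let
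\[
K_{r,\varepsilon}=\{x:|x'|\le r,\ \varepsilon|x'|^2+|x''|^2\le1\},\qquad a(r,\varepsilon)=\bC_q(K_{r,\varepsilon},L).
\]
Up to a null set, the normal at $x$ lies in $L$ exactly when $|x'|^2/r^2>\varepsilon|x'|^2+|x''|^2$. So $a(r,\varepsilon)$ is continuous, by \eqref{eq:cone} and dominated convergence.

Substituting $x'=ry'$ and $x''=y''$, we see that $a(r,0)$ is the probability of the event $|y'|>|y''|$ on the product of the two unit balls, for the density proportional to
\[
(r^2|y'|^2+|y''|^2)^{\frac{q-n-1}2}.
\]
The computation \eqref{eq:fraction} shows that $a(r,0)\to i/q$ as $r\to0$. With the two factors interchanged, it shows that $a(r,0)\to1-(n+1-i)/q$ as $r\to\infty$. Choose $r_1,r_2$ with $a(r_1,0)<a<a(r_2,0)$. These inequalities persist for a small $\varepsilon>0$, and so $a(r,\varepsilon)=a$ for some $r$.

Let $\mu=\bC_q(K_{r,\varepsilon},\cdot)$. By symmetry, $\mu|_L$ is $a$ times the uniform probability measure on $L\cap\Sn$. The rest of $\mu$ comes from a part of an ellipsoid, and is absolutely continuous. Thus $\mu$ has the required masses on subspaces, and it is the $q$-th dual curvature measure of a dilate of $K_{r,\varepsilon}$.

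Moreover, $\cM_q(\mu)=\{L\}$ and $L$ is strictly heavy. Theorem \ref{thm:main}(ii) gives a probability measure $\mu'$ with the same masses on all subspaces and no solution. Both measures satisfy \eqref{eq:hp}.\qed

\subsection{Proof of Theorem \ref{thm:cap}}
Let $G$ be generated by $-\mathrm{Id}$ and the reflection $R(x',x_{n+1})=(x',-x_{n+1})$. The measure $\bar\mu=\mu+R_*\mu$ is $G$-invariant. A $G$-invariant subspace $L$ either contains $E_{n+1}$ or lies in $E_{n+1}^\perp$. In the second case it has no mass, since $\theta<\frac\pi2$. Conversely, every subspace $L$ containing $E_{n+1}$ is $G$-invariant and satisfies $\bar\mu(L)/|\bar\mu|=\mu(L)/|\mu|$.

Thus (i) is case (A) for $\bar\mu/|\bar\mu|$. Under (ii) we are in case (B), and $\cM$ consists of the planes $\spn\{u,E_{n+1}\}$ with $u\in\supp\mu$. These planes span $\R^{n+1}$. By Lemma \ref{lem:sphere} with $W=\R E_{n+1}$, the complex $\Delta(\cM)$ is not contractible. In both cases, Theorem \ref{thm:gen} and a dilation give $K\in\cK_G$ with $\tC_{p,q}(K,\cdot)=\bar\mu$.

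By \eqref{eq:gauge}, $K$ is the intersection of its supporting half-spaces with normals in $S_\theta\cup RS_\theta$. For $x_{n+1}\geq0$ and $u\in S_\theta$, we have $\langle x,Ru\rangle\le\langle x,u\rangle$ and $h_K(Ru)=h_K(u)$. Hence $\widehat\Sigma=K\cap\{x_{n+1}\geq0\}$ has the required form, with $h=h_K|_{S_\theta}$.

By symmetry and convexity, an outer normal at a boundary point $x$ of $K$ with $x_{n+1}\neq0$ satisfies $x_{n+1}\nu_{n+1}\geq0$. So the upper part of $\partial K$ contributes exactly $\bar\mu|_{S_\theta}=\mu$ to \eqref{eq:def}.\qed

\begin{rem}
The condition at the pole in Theorem \ref{thm:cap}(ii) cannot be dropped. Let $n=1$, $q=2$ and $\theta\geq\frac\pi3$. Consider the normals $E_2$ and $(\pm\sin\frac\pi3,\cos\frac\pi3)$, with support numbers $1$ and $H$. All three edges are present exactly when $H>\frac12$. The mass at the pole is then $(2H-1)H^{p-1}$ times the mass at either of the other two normals, and this ratio is bounded for $p<0$.
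\end{rem}

\begin{thebibliography}{BLYZZ19}

\bibitem[BHP18]{BHP18}
K. J. B\"or\"oczky, M. Henk, H. Pollehn, \textit{Subspace concentration of dual curvature measures of symmetric convex bodies}, J. Differential Geom. \textbf{109} (2018), 411--429.

\bibitem[BLYZ13]{BLYZ13}
K. J. B\"or\"oczky, E. Lutwak, D. Yang, G. Zhang, \textit{The logarithmic Minkowski problem}, J. Amer. Math. Soc. \textbf{26} (2013), 831--852.

\bibitem[BLYZZ19]{BLYZZ19}
K. J. B\"or\"oczky, E. Lutwak, D. Yang, G. Zhang, Y. Zhao, \textit{The dual Minkowski problem for symmetric convex bodies}, Adv. Math. \textbf{356} (2019), 106805.

\bibitem[CM12]{CM12}
A. Carlotto, A. Malchiodi, \textit{Weighted barycentric sets and singular Liouville equations on compact surfaces}, J. Funct. Anal. \textbf{262} (2012), 409--450.

\bibitem[CHZ19]{CHZ19}
C. Chen, Y. Huang, Y. Zhao, \textit{Smooth solutions to the $L_p$ dual Minkowski problem}, Math. Ann. \textbf{373} (2019), 953--976.

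\bibitem[DM08]{DM08}
Z. Djadli, A. Malchiodi, \textit{Existence of conformal metrics with constant $Q$-curvature}, Ann. of Math. (2) \textbf{168} (2008), 813--858.

\bibitem[Fol66]{F66}
J. Folkman, \textit{The homology groups of a lattice}, J. Math. Mech. \textbf{15} (1966), 631--636.

\bibitem[Gao26]{G26}
Y. Gao, \textit{The capillary $L_p$ dual Minkowski problem for $p>q$ in higher dimensions}, arXiv:2609.07158 (2026).

\bibitem[GLW22]{GLW22}
Q. Guang, Q.-R. Li, X.-J. Wang, \textit{The $L_p$-Minkowski problem with super-critical exponents}, arXiv:2203.05099 (2022).

\bibitem[HP18]{HP18}
M. Henk, H. Pollehn, \textit{Necessary subspace concentration conditions for the even dual Minkowski problem}, Adv. Math. \textbf{323} (2018), 114--141.

\bibitem[HHY26]{HHY26}
J. Hu, Y. Hu, B. Yang, \textit{Capillary John ellipsoid theorem with applications to capillary curvature problems}, arXiv:2603.27252 (2026).

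\bibitem[HLYZ16]{HLYZ16}
Y. Huang, E. Lutwak, D. Yang, G. Zhang, \textit{Geometric measures in the dual Brunn-Minkowski theory and their associated Minkowski problems}, Acta Math. \textbf{216} (2016), 325--388.

\bibitem[HZ18]{HZ18}
Y. Huang, Y. Zhao, \textit{On the $L_p$ dual Minkowski problem}, Adv. Math. \textbf{332} (2018), 57--84.

\bibitem[LYZ18]{LYZ18}
E. Lutwak, D. Yang, G. Zhang, \textit{$L_p$ dual curvature measures}, Adv. Math. \textbf{329} (2018), 85--132.

\bibitem[MWW25]{MWW25}
X. Mei, G. Wang, L. Weng, \textit{The capillary Minkowski problem}, Adv. Math. \textbf{469} (2025), 110230.

\bibitem[Sch14]{S14}
R. Schneider, \textit{Convex bodies: the Brunn-Minkowski theory}, second expanded edition, Cambridge University Press, Cambridge, 2014.

\bibitem[XY26]{XY26}
G. Xiong, K. Yang, \textit{The uniqueness and non-uniqueness of solutions to the even dual Minkowski problem}, arXiv:2608.01912 (2026).

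\bibitem[Zha18]{Z18}
Y. Zhao, \textit{Existence of solutions to the even dual Minkowski problem}, J. Differential Geom. \textbf{110} (2018), 543--572.

\bibitem[Zhu15]{Zhu15}
G. Zhu, \textit{The centro-affine Minkowski problem for polytopes}, J. Differential Geom. \textbf{101} (2015), 159--174.

\bibitem[Zhu17]{Zhu17}
G. Zhu, \textit{The $L_p$ Minkowski problem for polytopes for $p<0$}, Indiana Univ. Math. J. \textbf{66} (2017), 1333--1350.

\end{thebibliography}
\end{document}
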